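\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\gap}{gap}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
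\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Optimal regularity for linear statistics]{Optimal regularity for global and mesoscopic linear statistics of generalized Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the central limit theorem for $\Tr g((H-E_0)/\eta_0)$, where $H$ is a real or complex generalized Wigner matrix, for every $g\in H^s(\R)$ with $s>1/2$. The entries may be discrete, $E_0$ may be a spectral edge, and $\eta_0$ may be any scale that contains a diverging number of eigenvalues. If the entries have bounded densities, the theorem holds for every $g\in H^{1/2}(\R)$, which is the regularity conjectured by Johansson. For matrices of random signs we show that it fails in $H^{1/2}(\R)$.
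\end{abstract}
\maketitle

\section{Introduction}

\subsection{Linear eigenvalue statistics of Wigner matrices}
Let $H$ be an $N\times N$ Wigner matrix whose eigenvalues $\lambda_1\le\dots\le\lambda_N$ follow the semicircle density $\rho_{sc}(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$. For smooth $f$, the statistic $\Tr f(H)=\sum_if(\lambda_i)$ has Gaussian fluctuations of order one \cite{Jo,LP}. The limiting variance is a squared norm of type $H^{1/2}$, and Johansson \cite[Remark 2.5]{Jo} conjectured, in the setting of invariant ensembles, that its finiteness suffices for the central limit theorem (CLT).

For Wigner matrices, Shcherbina \cite{Sh} reached $H^{3/2+\eps}$, and Sosoe and Wong \cite{SW} reached $H^{1+\eps}$. Kopel \cite{Ko} obtained the optimal condition for the GUE. Landon and Sosoe \cite{LS} proved the CLT for $H^{1/2+\eps}$ functions supported in the bulk, when the entries are identically distributed with a smooth sub-Gaussian density. They left discrete entries open. Zhang \cite{Zh} recently treated $H^{1/2+\eps}$ functions for Gaussian $\beta$-ensembles. We know of no earlier proof at the endpoint $H^{1/2}$, even for the GOE.

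Mesoscopic statistics correspond to
\begin{equation}\label{f}
f(x)=g\Big(\frac{x-E_0}{\eta_0}\Big)
\end{equation}
with $\eta_0\to0$. For Wigner matrices in the bulk, the CLT was established for $\eta_0\ge N^{-1+c}$ by He and Knowles \cite{HK}; see also \cite{LS0}.

\subsection{Generalized Wigner matrices}
In a generalized Wigner matrix the variances of the entries are of order $1/N$ and sum to one along each row. For this class, Li and Xu \cite{LX} proved the CLT for $g\in C^2_c(\R)$ when $N\eta_0\sqrt{\kappa_0+\eta_0}\ge N^{c}$, where $\kappa_0$ is the distance to the nearest edge. Mesoscopic CLTs have since been obtained for Wigner-type matrices \cite{Ri} and for correlated matrices \cite{EL}.

We keep the assumptions of \cite{LX} on the matrix and determine the Sobolev regularity that the CLT requires. It holds for $g\in H^s$ with any $s>1/2$, as soon as $N\eta_0\sqrt{\kappa_0+\eta_0}\to\infty$. It holds for $g\in H^{1/2}$ if the entries have bounded densities, and it can fail in $H^{1/2}$ for discrete entries.

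The main step is a variance bound without any factor $N^\eps$. As in \cite{SW,LS}, we split $f$ according to frequency. Frequencies up to slightly more than $N$ are treated in three steps.
\begin{enumerate}
\item We prove exponential integrability of $\Tr f$ in terms of the $H^{1/2}$ norm for the GOE and GUE. We use the superposition identity of Forrester and Rains \cite{FR}, Pfaffian spin correlations like those of \cite{TZ}, and log-concave polynomials \cite{ALOV,BH}. The idea of applying such polynomials to this problem is from \cite{Zh}.
\item If $H$ has a Gaussian component of variance $N^{-c}$, we show that every event for the whole spectrum that is unlikely for the Gaussian ensemble is unlikely for $H$. This combines Wang's Harnack inequality \cite{Wa} with a convexity argument related to the local relaxation flow \cite{ESY} and to the two-scale method of \cite{GOVW}.
\item We remove the Gaussian component by extrapolating in its variance. This is a high-order version of the comparison method of \cite{TV}. It takes the place of the reverse heat flow \cite{EPRSY}, and is similar in spirit to \cite{CGTV}.
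\end{enumerate}
Higher frequencies are handled by cancellation. Below $N^{3/2}$ we integrate by parts along a vector field that translates nearby eigenvalues. Above $N^{3/2}$ we resample a few entries. For discrete entries this requires that eigenvectors have no arithmetic structure, an idea familiar from \cite{RV,NTV}.

\smallskip
{\it Notation.} We write $X\prec Y$ if $\P(|X|>N^\eps Y)\le N^{-D}$ for all $\eps,D>0$ and large $N$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Constants $c,C$ may depend on the constants in our assumptions, and $X\sim Y$ means $cY\le X\le CY$. With $\hat f(\xi)=(2\pi)^{-1/2}\int f(x)\ee^{-\ii\xi x}\dd x$, we put
\[
\|f\|_{H^s}^2=\int(1+|\xi|)^{2s}|\hat f|^2\dd\xi,\qquad [f]^2=\iint\frac{|f(x)-f(y)|^2}{(x-y)^2}\dd x\dd y=2\pi\int|\xi||\hat f|^2\dd\xi .
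\]
The number of eigenvalues in $I$ is $n_I$. We fix a smooth even function $u$ that is nonincreasing on $[0,\infty)$, equals $1$ on $[-1,1]$, and vanishes outside $[-2,2]$.

\section{Main results}

\begin{assumption}\label{ass}
The matrix $H$ is real symmetric $(\beta=1)$ or complex Hermitian $(\beta=2)$. The real and imaginary parts of the entries $H_{ab}$, $a\le b$, are independent and centered. If $\beta=2$, then $\E H_{ab}^2=0$ for $a\ne b$. The matrix $S$ of variances $s_{ab}=\E|H_{ab}|^2$ satisfies $\sum_bs_{ab}=1$ and $s_{ab}\sim N^{-1}$. Finally, $\E|\sqrt NH_{ab}|^k\le C_k$ for all $k$.
\end{assumption}

Write $H=N^{-1/2}\sum_ex_eB_e$. Here $B_e$ runs over the matrices $\mathbf e_a\mathbf e_a^*$ and $\mathbf e_a\mathbf e_b^*+\mathbf e_b\mathbf e_a^*$ $(a<b)$, and for $\beta=2$ also over $\ii(\mathbf e_a\mathbf e_b^*-\mathbf e_b\mathbf e_a^*)$. The coordinates $x_e$ are real and independent, with variances $\sigma_e^2\sim1$. For the endpoint we use the condition
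\begin{equation}\tag{D}
\text{the $x_e$ have densities bounded by a constant independent of $e$ and $N$.}
\end{equation}
Define $a_j(f)=\frac2\pi\int_0^\pi f(2\cos\vartheta)\cos(j\vartheta)\dd\vartheta$ and
\begin{equation}\label{V}
V(f)=\sum_{j\ge1}v_ja_j(f)^2,\qquad v_1=\tfrac14\Tr S,\quad v_2=\tfrac14\Var\Tr H^2,\quad v_j=\frac j{2\beta}\Tr S^j\quad(j\ge3).
\end{equation}
All test functions are real, and for $s>1/2$ we take the continuous representative of an element of $H^s$.

\begin{theorem}[Variance bound]\label{thm:var}
Let $H$ satisfy Assumption \ref{ass}. For every $s>1/2$ and $f\in H^s(\R)$,
\[
\Var\Tr f(H)\le C_s\big(\|f\|_{H^{1/2}}^2+N^{1-2s}\|f\|_{H^s}^2\big).
\]
If \textup{(D)} holds, then $\Var\Tr f(H)\le C\|f\|_{H^{1/2}}^2$ for every $f\in H^{1/2}(\R)$.
\end{theorem}

\begin{theorem}[CLT]\label{thm:clt}
Let $H$ satisfy Assumption \ref{ass}. Let $E_0\in[-2,2]$ and $\eta_0\in(0,1]$, possibly depending on $N$, satisfy
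\begin{equation}\label{range}
N\eta_0\sqrt{\kappa_0+\eta_0}\to\infty,\qquad\kappa_0=2-|E_0|.
\end{equation}
Suppose that $g\in H^s(\R)$ for some $s>1/2$, or that $g\in H^{1/2}(\R)$ and \textup{(D)} holds. Then $f$ in \eqref{f} satisfies $V(f)\le C[g]^2$, $\Var\Tr f(H)-V(f)\to0$, and
\[
\E\exp\big(\ii\lambda(\Tr f(H)-\E\Tr f(H))\big)-\exp\big(-\lambda^2V(f)/2\big)\to0,\qquad\lambda\in\R .
\]
\end{theorem}

\begin{theorem}[Universal mesoscopic CLTs]\label{thm:meso}
In Theorem \ref{thm:clt}, let $E_0$ be fixed and $\eta_0\to0$. Then $\Tr f(H)-\E\Tr f(H)$ converges in law to a centered Gaussian with variance
\[
\frac1{\beta\pi}\int|\xi||\hat g(\xi)|^2\dd\xi\quad\text{if }|E_0|<2,\qquad\frac1{2\beta\pi}\int|\xi||\hat h(\xi)|^2\dd\xi\quad\text{if }E_0=\pm2,
\]
where $h(x)=g(\mp x^2)$.
\end{theorem}

\begin{proposition}[Failure at the endpoint for discrete entries]\label{prop:sharp}
Let $\beta=1$ and let the $x_e$ be uniform signs. There is a continuous, compactly supported $g\in H^{1/2}(\R)$ such that $\Tr g(H)-\alpha_N$ is not tight for any choice of constants $\alpha_N$.
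\end{proposition}

\begin{remark}
For $s<1/2$ the space $H^s$ contains indicators of intervals, for which the variance diverges. If the quantity in \eqref{range} stays bounded and $0\le g\in C_c^\infty$, the statistic is nonnegative with bounded mean, so it has no nondegenerate Gaussian limit.

Every $f$ with $V(f)<\infty$ agrees on $[-2,2]$ with an element of $H^{1/2}(\R)$. Some condition outside $[-2,2]$ is needed, as $f=\mathbf 1_{(2,3)}$ shows. In this sense Theorem \ref{thm:clt} confirms Johansson's conjecture under (D). Our results concern fluctuations about the mean; we do not extend the expansion of $\E\Tr f(H)$ in \cite{LX}.
\end{remark}

\section{Preliminaries}

\subsection{The semicircle law and the variance matrix}
Let $m(z)$ be the Stieltjes transform of $\rho_{sc}$ and put $r=-m(z)$. Then $|r|<1$, $z=r+r^{-1}$ and $z+2m=r^{-1}-r=\sqrt{z^2-4}$. With $T_j$ the Chebyshev polynomials,
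\begin{equation}\label{gen}
\frac{r^{-1}-r}{x-z}=-1-2\sum_{j\ge1}r^jT_j(x/2).
\end{equation}
We have $\Tr S^j\sim1$ for all $j\ge1$. Since $\Tr S^2\le C$ and the nontrivial eigenvalues of $S$ lie in $[-1+c,1-c]$,
\begin{equation}\label{Sj}
|\Tr S^j-1|\le C\ee^{-cj}.
\end{equation}
The Joukowski map and Dirichlet's principle show that $\sum_jja_j(f)^2\le C[f]^2$. Hence $V(f)\le C[f]^2$.

Let $U$ be the Gaussian matrix with density proportional to $\exp(-\frac14\beta N_\beta\Tr U^2)$, where $N_\beta=N+\frac2\beta-1$. It satisfies Assumption \ref{ass}. The law of its spectrum is denoted by $\nu$.

\subsection{Local laws}
Let $G(z)=(H-z)^{-1}$, let $\mathbf u_i$ be the normalized eigenvectors, and define $\gamma_i\in[-2,2]$ by $\int_{-2}^{\gamma_i}\rho_{sc}=i/N$. Put $\hat\imath=\min(i,N+1-i)$.

\begin{theorem}[\cite{EYY}, \cite{BEKYY}, {\cite[Theorem 3.3, Lemma 4.3, Remark 4.5]{LX}}]\label{thm:ll}
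Under Assumption \ref{ass}, $|\lambda_i-\gamma_i|\prec N^{-2/3}\hat\imath^{-1/3}$ and $\|\mathbf u_i\|_\infty\prec N^{-1/2}$. Let $N^{-1/2}\le\eta\le1$, and let $z,z'$ have real parts in $[-5,5]$ and imaginary parts of modulus in $[\eta,10]$. Put $r'=-m(z')$. Then, for deterministic unit vectors $\mathbf v,\mathbf w$,
\begin{gather}
|\langle\mathbf v,(G-m)\mathbf w\rangle|\prec\eta^{-C}N^{-1/2},\qquad\Big|\sum_bs_{ab}G_{bb}-m\Big|\prec\eta^{-C}N^{-1},\label{ll}\\
\Big|\sum_{a\ne b}s_{ab}G_{ab}(z)G_{ba}(z')-\sum_{j\ge2}(rr')^j\Tr S^j\Big|\prec\eta^{-C}N^{-1/4}.\label{two}
\end{gather}
\end{theorem}

The rigidity estimate and an integration by parts give, for locally Lipschitz $\varphi$,
\begin{equation}\label{rig}
\Big|\Tr\varphi(H)-N\int\varphi\rho_{sc}\Big|\prec\int_{-2}^2|\varphi'|+N^{-2/3}\sup_{|x|\le2+N^{-1/2}}|\varphi'(x)| .
\end{equation}

\subsection{Derivatives in the matrix entries}
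We regard functions of $H$ as functions of $x=(x_e)$ and write $\partial_e=\partial/\partial x_e$. For a function $\psi$, define $\psi_e$ by $\psi(H)=\sum_e\psi_eB_e$. Put $\wt X=\sum_ex_eB_e/(\sigma_e^2\Tr B_e^2)$, so that
\[
\sum_e\sigma_e^{-2}x_e\psi_e=\Tr\wt X\psi(H).
\]
Let $\cG_\eps$ be the set on which $\|\wt X\|\le N^{1/2+\eps}$ and $\max_{a,b}|G_{ab}(z)|\le N^\eps$ for all $|\Im z|\ge1/N$. It holds w.o.p., by Theorem \ref{thm:ll} and the standard norm bound for matrices with independent entries. On $\cG_\eps$ we have $\|\mathbf u_i\|_\infty^2\le N^{\eps-1}$, and $n_I\le CN^\eps$ whenever $|I|\le C/N$. By the resolvent identity, for small $\eps$:
\begin{equation}\label{stable}
\text{changing at most $N^{1/4}$ coordinates by $O(N^\eps)$ each maps $\cG_\eps$ into $\cG_{2\eps}$.}
\end{equation}

For $\theta\ge N^{-1/2}$, let $\cS(\theta)$ be the class of smooth functions $F$ whose derivatives are bounded by polynomials in $N$ and $|x|$, and which satisfy
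\[
|\partial^\alpha F|\le C_{\alpha,\eps}N^{C_\alpha\eps}\theta^{|\alpha|}\quad\text{on }\cG_\eps
\]
for all multi-indices $\alpha$ and all small $\eps$. The constants are uniform over the families that we consider. The class is closed under products. We use the cumulant expansion \cite[Lemma 4.2]{LX},
\begin{equation}\label{cum}
\E[x_eF]=\sum_{j=1}^l\frac{c_{j+1}(x_e)}{j!}\E\,\partial_e^jF+R_l ,
\end{equation}
where $c_j$ is the $j$-th cumulant. By \eqref{stable}, $|R_l|\prec\theta^{l+1}$ if $F\in\cS(\theta)$.

\begin{lemma}\label{lem:der}
Let $\Lambda\ge N$, $L\ge1/\Lambda$ and $\theta=\Lambda N^{-3/2}$. Let $\varphi$ be supported in an interval of length $L$, with $\|\varphi^{(j)}\|_\infty\le C_j\Lambda^j$. Then on $\cG_\eps$,
\[
N\max_{a,b}|\partial^\alpha\varphi(H)_{ab}|+\|\partial^\alpha\varphi(H)\|_{\mathrm{tr}}\le C_\alpha N^{C_\alpha\eps}L\Lambda\,\theta^{|\alpha|}.
\]
\end{lemma}

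\begin{proof}
Let $k=|\alpha|$ and $\tilde\varphi(x+\ii y)=u(2\Lambda y)\sum_{j\le k+2}(\ii y)^j\varphi^{(j)}(x)/j!$. Then $\bar\partial\tilde\varphi$ is supported in $|y|\le1/\Lambda$ and is bounded by $C\Lambda(\Lambda|y|)^{k+2}$. In this region $|G_{ab}|\le N^\eps(N|y|)^{-1}$ by \cite[Lemma 10.2]{BK}. The derivative $\partial^\alpha G$ is $N^{-k/2}$ times a bounded sum of products $GB_{e_1}G\cdots B_{e_k}G$. Its entries are therefore at most $CN^{C\eps}N^{-k/2}(N|y|)^{-k-1}$. For $k\ge1$, its trace norm is at most $N$ times this, because $\|G\mathbf e_a\|^2=\Im G_{aa}/y$. Now integrate in the Helffer--Sj\"ostrand formula $\varphi(H)=\pi^{-1}\int\bar\partial\tilde\varphi\,G$. For $k=0$, bound the trace norm by counting eigenvalues.
\end{proof}

For $0\le t\le1/2$, let $H^t$ have coordinates
\[
x_e^t=\frac{b_ex_e}{1-t}+\sqrt t\,\sigma_eg_e ,
\]
where $b_e$ is Bernoulli with mean $(1-t)^3$, $g_e$ is standard Gaussian, and all variables are independent. The first three moments of $x_e^t$ do not depend on $t$. In particular $H^t$ satisfies Assumption \ref{ass} with the same $S$, uniformly in $t$.

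\begin{lemma}\label{lem:int}
If $0\le\tau<1/2$ and $F\in\cS(N^{-1/2+\tau})$, then $|\partial_t^k\E F(H^t)|\prec N^{4k\tau}$ for each $k\ge1$, uniformly in $t$.
\end{lemma}

\begin{proof}
For $j\ge1$, the functional $\varphi\mapsto\partial_t^j\E\varphi(x_e^t)$ is an expectation of derivatives of $\varphi$ of order at most $2j$. They are evaluated at $x_e/(1-t)+\sqrt t\sigma_eg_e$ or at $\sqrt t\sigma_eg_e$, with weights polynomial in $x_e$. The functional annihilates cubic polynomials. After subtracting a Taylor polynomial, it therefore involves only derivatives of order at least four, at points of size at most $N^\eps$ up to a negligible error. By the product rule, $\partial_t^k\E F(H^t)$ is a sum of terms in which such functionals act on $l\le k$ distinct coordinates. There are $O(N^{2l})$ such terms, and by \eqref{stable} each is $O_\prec(N^{4l(-1/2+\tau)})$.
\end{proof}

\subsection{Frequency decomposition}
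We say that $f$ \emph{has frequency $\Lambda$} if $\hat f$ is supported in $\Lambda/2\le|\xi|\le2\Lambda$. Let $\hat f_{\le\Lambda}=u(\cdot/\Lambda)\hat f$. Then $f_\Lambda=f_{\le\Lambda}-f_{\le\Lambda/2}$ has frequency $\Lambda$.

If $\hat f$ is supported in $[-2\Lambda,2\Lambda]$ and $\ell\ge1/\Lambda$, then for any measure $\mathsf m$,
\begin{equation}\label{sample}
\int|f|^2\dd\mathsf m\le C\Lambda\|f\|_2^2\sup_{|I|=\ell}\mathsf m(I).
\end{equation}
This follows from $\sup_I|f|^2\le\int_I(\ell^{-1}|f|^2+2|ff'|)$. We also need, for $q\ge2$,
\begin{equation}\label{besov}
\iint\frac{|f(x)-f(y)|^q}{(x-y)^2}\dd x\dd y\le(Cq[f])^q .
\end{equation}
To see this, use Bernstein's inequality to get
\[
|h|^{-1/q}\|f(\cdot+h)-f\|_q\le C\sum_{\Lambda\in2^{\mathbb Z}}\min(1,\Lambda|h|)(\Lambda|h|)^{-1/q}[f_\Lambda].
\]
The kernel has sum over $\Lambda$, and integral against $\dd h/|h|$, at most $Cq$. Schur's test and $\ell^2\subset\ell^q$ give \eqref{besov}.

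\section{Proof of Theorems \ref{thm:var}, \ref{thm:clt} and \ref{thm:meso}}

We rely on four propositions, which are proved in Sections \ref{sec:gauss}--\ref{sec:high}.

\begin{proposition}\label{prop:gauss}
If $f$ is bounded and continuous and $[f]\le c$, then $\E_\nu\exp|\Tr f-\E_\nu\Tr f|\le C$.
\end{proposition}

Put $Y_j=\Tr T_j(H/2)-N\int T_j(x/2)\rho_{sc}(x)\dd x$ and $k_4=N^{-2}\sum_ec_4(x_e)$. Let $\mathsf b_{2j}=(\frac1\beta-\frac12)\Tr S^j+k_4\delta_{j2}$ for $j\ge2$, and let all other $\mathsf b_j$ be zero.

\begin{proposition}\label{prop:cheb}
Let $\mathsf Y_j$ be independent Gaussians with means $\mathsf b_j$ and variances $v_j$. For $M\ge2$ and $\Phi:\R^M\to\C$ with partial derivatives of orders $0,\dots,5$ bounded by one,
\[
|\E\Phi(Y_1,\dots,Y_M)-\E\Phi(\mathsf Y_1,\dots,\mathsf Y_M)|\le CM^CN^{-c}.
\]
\end{proposition}

\begin{proposition}\label{prop:comp}
Let $\zeta$ be either zero or an independent uniform variable on $[0,1]$. Let $\mu$ be the law of the spectrum of $(1+\zeta/N)H^t$. There is $c_*>0$ such that the following holds for $N^{-c_*}\le t\le c_*$ and large $N$.
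\begin{enumerate}
\item[(a)] For each $\eps>0$, $\mu$ is at negligible total variation distance from a probability measure $p\nu$ with
\[
\int p^2\dd\nu\le\exp(N^\eps/t),\qquad\int|\nabla\log p|^2p\,\dd\nu\le N^{1+\eps}t^{-2}.
\]
\item[(b)] If $\zeta$ is uniform, or if $H$ satisfies \textup{(D)}, then $\mu(A)\le C\nu(A)^{c_*}+N^{-c_*}$ for all Borel sets $A\subset\R^N$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:high}
Fix $0<\tau\le1/200$. Let $f$ have frequency $\Lambda\ge N^{1+\tau}$, with $\Lambda\|f\|_2^2\le1$. Then $\E(\Tr f(H))^2\prec N^{13\tau}$. If \textup{(D)} holds and $\Lambda\le N^3$, then $\E(\Tr f(H))^2\prec N^{-\tau}$.
\end{proposition}

The first three propositions control the low frequencies.

\begin{lemma}\label{lem:low}
For each even $q$ there is $\tau>0$ with the following property. If $N\le\Lambda\le N^{1+\tau}$ and $\hat f$ is supported in $[-2\Lambda,2\Lambda]$, then
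\[
\|\Tr f(H)-\E_\nu\Tr f\|_{L^q}\le C_q(\Lambda/N)^{1/q}\|f\|_{H^{1/2}}.
\]
Under \textup{(D)} the factor $(\Lambda/N)^{1/q}$ can be omitted.
\end{lemma}

\begin{proof}
Let $\|f\|_{H^{1/2}}=1$. At negligible cost we replace $f$ by $\varphi=u(\cdot/3)f$, which satisfies
\begin{equation}\label{class}
\operatorname{supp}\varphi\subset[-6,6],\qquad[\varphi]\le C,\qquad\|\varphi^{(j)}\|_\infty\le C_jN\Lambda^j .
\end{equation}
For any $\varphi$ obeying \eqref{class}, put $X_\zeta(H)=\Tr\varphi((1+\zeta/N)H)-\E_\nu\Tr\varphi$ and $h(t)=\E X_\zeta(H^t)^q$. We take $\zeta=0$ under (D), and $\zeta$ uniform otherwise.

Let $5\tau=c_*/(2q)$ and $N^{-5\tau}\le t\le c_*$. Propositions \ref{prop:gauss} and \ref{prop:comp}(b) give
\[
\P(|X_\zeta(H^t)|>y)\le C\ee^{-cy}+N^{-c_*}.
\]
For $y\ge N^{2\eps}/t$ this probability is negligible, by Proposition \ref{prop:comp}(a) and the Cauchy--Schwarz inequality. Since $|X_\zeta|\le CN^2$, we obtain $h(t)\le C_q+CN^{-c_*}(N^{2\eps}/t)^q\le C_q$.

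By Lemmas \ref{lem:der} and \ref{lem:int}, $|h^{(k)}|\prec N^{C_q+4k\tau}$, where $C_q$ does not depend on $k$. We take the $k$-th finite difference with step $t=N^{-5\tau}$:
\[
h(0)\le2^k\max_{1\le j\le k}h(jt)+t^k\sup|h^{(k)}| .
\]
For a large fixed $k$ the last term tends to zero. Thus $h(0)\le C_q$, which is the claim under (D).

In general we have shown that $\E\int_0^1X_\zeta^q\dd\zeta\le C_q$. The function $\varphi_1=x\varphi'/\Lambda$ also obeys \eqref{class}, and
\[
\partial_\zeta X_\zeta=\frac\Lambda{N+\zeta}\Tr\varphi_1((1+\zeta/N)H).
\]
Gaussian integration by parts gives $\Lambda\E_\nu\Tr\varphi_1=\frac12\beta N_\beta\Cov(\Tr\varphi(U),\Tr U^2)$, which is $O(N)$ by Proposition \ref{prop:gauss}. Hence $\E\int_0^1|\partial_\zeta X_\zeta|^q\dd\zeta\le C_q(\Lambda/N)^q$. We conclude by H\"older's inequality from
\[
X_0^q\le\int_0^1\big(X_\zeta^q+q|X_\zeta|^{q-1}|\partial_\zeta X_\zeta|\big)\dd\zeta .\qedhere
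\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Choose an even $q$ with $1/q<s-1/2$, and write $f=f_{\le N}+\sum_\Lambda f_\Lambda$ over $\Lambda=2N,4N,\dots$. Lemma \ref{lem:low} gives $\Var\Tr f_{\le N}(H)\le C\|f\|_{H^{1/2}}^2$. For every $\Lambda$,
\[
(\Var\Tr f_\Lambda(H))^{1/2}\le C(\Lambda/N)^{1/q}\|f_\Lambda\|_{H^{1/2}}\le C(\Lambda/N)^{1/q}\Lambda^{1/2-s}\|f\|_{H^s}.
\]
For $\Lambda\le N^{1+\tau}$ this is Lemma \ref{lem:low}. For larger $\Lambda$ it follows from Proposition \ref{prop:high}, applied with an exponent much smaller than $\tau/q$. Summing over $\Lambda$ proves the first claim.

Under (D), apply Lemma \ref{lem:low} to $f_{\le N^{1+\tau}}$. The $O(\log N)$ pieces with frequency between $N^{1+\tau}$ and $N^3$ contribute $o(1)\|f\|_{H^{1/2}}^2$, by Proposition \ref{prop:high}. Let $\tilde f$ be the remainder. The diagonal entries have densities bounded by $C\sqrt N$, so Wegner's spectral averaging estimate \cite{We} gives $\E n_I\le CN^{3/2}|I|$. Therefore
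\[
\E(\Tr\tilde f(H))^2\le N\E\Tr\tilde f^2(H)\le CN^{5/2}\|\tilde f\|_2^2\le CN^{-1/2}\|f\|_{H^{1/2}}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
We have $\|f\|_{H^s}^2\le\eta_0^{1-2s}\|g\|_{H^s}^2$ for $s\ge1/2$, and $N\eta_0\to\infty$. By Theorem \ref{thm:var} and $V(f)\le C[g]^2$, it suffices to treat a dense set of $g$. We take the real finite sums $g(x)=\sum_k\alpha_k(x-w_k)^{-1}$ with $w_k\notin\R$. They are dense in $H^s$, because a real element of $H^{-s}$ with vanishing Cauchy transform is zero. Then $f=\eta_0\sum_k\alpha_k(x-z_k)^{-1}$, where $z_k=E_0+\eta_0w_k$.

Let $g$ be any fixed rational function that vanishes at infinity and has no real poles. Then $\|f_\Lambda\|_{H^{1/2}}+\|f_\Lambda\|_\infty\le C\ee^{-c\Lambda\eta_0}$. By Lemma \ref{lem:low}, and the trivial bound for $\Lambda>N^{1+\tau}$, we get $\|\Tr f(H)-\E_\nu\Tr f\|_{L^4}\le C$. We also have
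\[
\sup_x\Big|\E_\nu n_{(-\infty,x]}-N\int_{-\infty}^x\rho_{sc}\Big|\le C .
\]
For the GUE this is proved in \cite{GT}. For the GOE it follows from the GUE case, \eqref{FR} below, and the interlacing of minors. Hence
\begin{equation}\label{L4}
\Big\|\Tr f(H)-N\int f\rho_{sc}\Big\|_{L^4}\le C ,
\end{equation}
and the same holds for $H^t$. By uniform integrability, it is now enough to prove asymptotic normality with variance $V(f)$ for some deterministic centering. Fix a small $c_1>0$.

{\it Case 1: $\eta_0\ge N^{-c_1}$.} By \eqref{gen}, $|a_j(f)|\le C\ee^{-c\eta_0j}$. On the event $\|H\|\le2+N^{-1/2}$, we can therefore truncate the Chebyshev series of $f$ at $M=\lceil N^{2c_1}\rceil$ with negligible error. Apply Proposition \ref{prop:cheb} to $\exp(\ii\lambda\sum_{j\le M}a_j(f)y_j)$.

{\it Case 2: $\eta_0<N^{-c_1}$.} Let $F=\exp(\ii\lambda\Tr f)$. The identity $\|G\mathbf e_a\|^2=\Im G_{aa}/\Im z$ shows that $F\in\cS(N^{-1/2})$. By Lemma \ref{lem:int} we may replace $H$ by $H^t$, where $t=N^{-\min(c_*,c_1/8)}$. We then replace the law of its spectrum by $p\nu$ from Proposition \ref{prop:comp}(a), with $\zeta=0$.

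Let $z$ be one of the $z_k$, $\mathring F=F-\E F$ and $\mathbf v=((\lambda_i-z)^{-1})_i$. Integration by parts along $\mathbf v$ gives the loop equation
\[
\E\Big[\mathring F\Big((\Tr G)^2+N_\beta(N+z\Tr G)+\big(\tfrac2\beta-1\big)\Tr G^2\Big)\Big]=\frac2\beta\E\big[\mathbf v\cdot\nabla F+\mathring F\,\mathbf v\cdot\nabla\log p\big].
\]
Put $Y(z)=\Tr G-Nm$. Then $(\Tr G)^2+N(N+z\Tr G)=N(z+2m)Y+Y^2$. By \eqref{L4}, $\E|Y|^2+\E|Y'|\le C\eta_0^{-2}$. Hence the left side equals $N(z+2m)\E[\mathring FY]+O(\eta_0^{-2})$. Again by \eqref{L4},
\[
\E[\mathbf v\cdot\nabla F]=-\ii\lambda N\,\E F\,\sum_k\alpha_k\eta_0\,\partial_{z_k}\frac{m(z)-m(z_k)}{z-z_k}+O(\eta_0^{-2}).
\]
Moreover $|z+2m|\sim\sqrt{\kappa_0+\eta_0}$ and $\E|\mathbf v|^2\le CN|z+2m|/\eta_0$.

We divide the loop equation by $N(z+2m)/\eta_0$. The errors $O(\eta_0^{-2})$ become $o(1)$ by \eqref{range}. The term with $\nabla\log p$ becomes $O(N^\eps t^{-1}\eta_0^{1/4})=o(1)$. Summing over $z=z_l$ with weights $\alpha_l$, we find that the characteristic function $\phi$ of the centered statistic satisfies $\phi'=-\lambda V_0\phi+o(1)$ locally uniformly, where
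\[
V_0=\frac2\beta\sum_{k,l}\alpha_k\alpha_l\eta_0^2\frac{m'(z_k)m'(z_l)}{(1-m(z_k)m(z_l))^2}=\frac1{2\beta}\sum_jja_j(f)^2 .
\]
The last identity follows from \eqref{gen}. Finally $V(f)-V_0\to0$, by \eqref{Sj} and $\sup_j|a_j(f)|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meso}]
We need the limit of $V(f)$. Since $V(f)\le C[g]^2$, we may assume that $g\in C_c^\infty$. As above, $V(f)=\frac1{2\beta}\sum_jja_j(f)^2+o(1)$. For $\varphi(\vartheta)=f(2\cos\vartheta)$, Douglas' formula reads
\[
\sum_jja_j(f)^2=\frac1{2\pi^2}\iint_{[-\pi,\pi]^2}\frac{(\varphi(\vartheta)-\varphi(\vartheta'))^2}{4\sin^2((\vartheta-\vartheta')/2)}\dd\vartheta\dd\vartheta' .
\]
In the bulk, $\varphi$ consists of two shrinking bumps, which converge after rescaling to $g$ and its reflection. At an edge it consists of one bump, which converges to $h$. The right side therefore tends to $[g]^2/\pi^2$ and $[h]^2/(2\pi^2)$ respectively.
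\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We construct $g_k\in C_c^\infty((-1,1))$ and $N_k$ inductively, starting from $N_0=1$. Choose a rapidly oscillating $\varphi_k\in C_c^\infty((-1,1))$ with $\|\varphi_k\|_\infty\le2^{-k}/N_{k-1}$, such that $\psi_k=g_1+\dots+g_{k-1}+\varphi_k$ has $\sum_{j\ge3}ja_j(\psi_k)^2\ge k^4$. By Theorem \ref{thm:clt}, there is $N_k>N_{k-1}$ such that $\sup_\alpha\P(|\Tr\psi_k(H)-\alpha|\le k)\le2/k$ in dimension $N_k$.

In this dimension only finitely many numbers can be eigenvalues, and a finite set has zero $H^{1/2}$ capacity. So there is a smooth $\chi_k$ with values in $[0,1]$, equal to one on that set, such that $g_k=\chi_k\varphi_k$ has $\|g_k\|_{H^{1/2}}\le2^{-k}$. The sum $g=\sum_kg_k$ converges uniformly and in $H^{1/2}$. In dimension $N_k$ we have $|\Tr g(H)-\Tr\psi_k(H)|\le1$, which proves the claim.
\end{proof}

\section{Proof of Proposition \ref{prop:gauss}}\label{sec:gauss}

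Let $w(x)=\ee^{-Nx^2/4}$ and $\Delta(\lambda)=\prod_{i<j}(\lambda_i-\lambda_j)$. In this section, GUE$_N$ has density proportional to $\Delta^2\prod w(\lambda_i)^2$. For $n\in\{N,N+1\}$, GOE$_n$ has $n$ points and density proportional to $|\Delta|\prod w(\lambda_i)$. Since $[f]$ is dilation invariant, it suffices to treat GUE$_N$ and GOE$_N$. Let $\|X\|_*=\inf\{K:\E\exp(|X-\E X|/K)\le2\}$, which is a seminorm. We must show that $\|\Tr f\|_*\le C[f]$.

\subsection{Hermite functions and the GUE}
Let $\phi_k$ be the orthonormal Hermite functions with $\phi_0\propto w$. Let $\cP_n=\operatorname{span}(\phi_0,\dots,\phi_{n-1})$, and let $K_n$ be the kernel of the projection onto $\cP_n$. Recall that
\begin{gather}
\phi_k'=\tfrac12\sqrt N\big(\sqrt k\,\phi_{k-1}-\sqrt{k+1}\,\phi_{k+1}\big),\qquad\phi_k''=-N^2Q_k\phi_k,\quad Q_k=\tfrac{2k+1}{2N}-\tfrac{x^2}4,\notag\\
K_n(x,y)=\sqrt{\frac nN}\,\frac{\phi_n(x)\phi_{n-1}(y)-\phi_{n-1}(x)\phi_n(y)}{x-y}=\frac{\phi_n(x)\phi_n'(y)-\phi_n'(x)\phi_n(y)}{N(x-y)}-\frac{\phi_n(x)\phi_n(y)}2 .\label{CD}
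\end{gather}
Put $\kappa(x)=\min(1,||x|-2|)+N^{-2/3}$, $\fn=N\kappa^{3/2}$, and $\fe(x)=\exp(-cN(|x|-2)_+^{3/2})$. For $|k-N|\le2$, the uniform Airy asymptotics \cite[Chapter 11]{Ol} give
\begin{equation}\label{herm}
|\phi_k|\le C\kappa^{-1/4}\fe,\qquad|\phi_k'|\le CN\kappa^{1/4}\fe,\qquad\int_2^\infty\phi_k\sim N^{-1/2}.
\end{equation}
In particular $K_n(x,x)\le CN\sqrt\kappa\,\fe$. For every interval $I$,
\begin{equation}\label{osc}
\Big|\int_I\phi_k\Big|\le CN^{-1/2}\sup_I\fn^{-1/2}.
\end{equation}
Within $CN^{-2/3}$ of $\pm2$ this follows from \eqref{herm}. Elsewhere, write $\phi_k=-\phi_k''/(N^2Q_k)$ and integrate by parts.

Let $\vartheta(x)=\int_0^x\kappa^{-1/2}$. For $|x-y|\le1$ we have $(x-y)^2\le C(\kappa(x)+\kappa(y))$ and $|\vartheta(x)-\vartheta(y)|\le C|x-y|(\kappa(x)+\kappa(y))^{-1/2}$. Using the second form of \eqref{CD} for $|x-y|\le1$ and the first otherwise, we get
\[
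K_N(x,y)^2\le C\frac{\vartheta'(x)\vartheta'(y)}{(\vartheta(x)-\vartheta(y))^2}.
\]
The measure $\kappa^{-1/2}\dd x$ is doubling, uniformly in $N$. Hence $\vartheta$ has a uniformly quasiconformal extension to the half-plane \cite{BA}. Such maps distort Dirichlet integrals by a bounded factor, so $[f\circ\vartheta^{-1}]\le C[f]$.

Let $P$ be the projection onto $\cP_N$. For GUE$_N$ we have $\E\ee^{\pm\Tr f}=\det(P\ee^{\pm f}P)$ on $\cP_N$. A product $A$ of two positive definite $N\times N$ matrices satisfies $\det A\le\exp(\Tr A-N)$. Therefore
\[
\E\ee^{\Tr f}\,\E\ee^{-\Tr f}\le\exp\iint\big(\cosh(f(x)-f(y))-1\big)K_N(x,y)^2\dd x\dd y .
\]
Expand the hyperbolic cosine and apply \eqref{besov} to $f\circ\vartheta^{-1}$. The right side is then bounded if $[f]\le c$. Jensen's inequality gives $\|\Tr f\|_*\le C[f]$ for GUE$_N$.

\subsection{Spin correlations of the GOE}
For GOE$_n$, put
\[
s(x)=\prod_i\sgn(x-\lambda_i),\qquad\chi(x)=\E s(x),\qquad J(x,y)=\sgn(x-y)\,\E s(x)s(y).
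\]
Let $I_j=[\gamma_{j-1},\gamma_j]$ for $1\le j\le N$. On $I_j$ we have $\fn\sim\hat\jmath$ and $N\sqrt\kappa\sim|I_j|^{-1}$.

\begin{lemma}\label{lem:spin}
For even $l$, $\sgn\Delta(x_1,\dots,x_l)\,\E\prod_is(x_i)=\Pf[J(x_i,x_j)]$. The one-point density satisfies $\rho_1\le CN\sqrt\kappa\,\fe$. For $x\in I_i$ and $y\in I_j$,
\begin{equation}\label{J}
J(x,y)^2\le\frac C{(1+|i-j|)^2}+\frac C{\max(\hat\imath,\hat\jmath)}.
\end{equation}
\end{lemma}

\begin{proof}
For any $l$, define
\[
F_l(x_1,\dots,x_l)=\sgn\Delta(x)\,\E\prod_is(x_i)=Z^{-1}\int\sgn\Delta(x,\lambda)\,\Delta(\lambda)\prod_iw(\lambda_i)\,\dd\lambda .
\]
As a function of $x_1$, it has three properties.
\begin{itemize}
\item It is orthogonal to $\cP_n$. Indeed, for a polynomial $p$ of degree less than $n$, the antisymmetrization of $p(x_1)\Delta(\lambda)$ in $(x_1,\lambda)$ vanishes.
\item Its derivative is $2\sum_{j\ge2}(-1)^j\delta(x_1-x_j)F_{l-2}^{(j)}$ plus an element of $\cP_n$. Here $F^{(j)}_{l-2}$ is $F_{l-2}$ with $x_1,x_j$ omitted.
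\item Its limits at $\pm\infty$ differ by the factor $(-1)^{n+l-1}$.
\end{itemize}
If a bounded function is orthogonal to $\cP_n$, its derivative is orthogonal to $\cP_{n-1}$. If this derivative also lies in $\cP_n$, it is a multiple of $\phi_{n-1}$. So the functions with both properties are the multiples of $\chi=F_1$.

For even $l$, the function $F_l-\sum_{j\ge2}(-1)^jJ(x_1,x_j)F^{(j)}_{l-2}$ is therefore a multiple of $\chi$. Its limits at $\pm\infty$ differ by $(-1)^{n+1}$, whereas $\chi(\infty)=1$ and $\chi(-\infty)=(-1)^n$. So it vanishes, and this is the Pfaffian recursion.

For $l=2$ the same observations give
\[
\partial_xJ=2\delta(x-y)-2K_n(x,y)+b(y)\phi_{n-1}(x),\qquad b(y)=\tfrac12\sqrt{Nn}\int J(x,y)\phi_n(x)\dd x .
\]
By the antisymmetry of $J$, we have $b\perp\phi_0$, $b\perp\phi_n$, and hence $b'=-\sqrt{Nn}\,\phi_n$. Also $\chi\perp\phi_0$ and $\chi'=a\phi_{n-1}$, where $|a|\le C\sqrt N$ by $|\chi|\le1$ and \eqref{herm}. By \eqref{osc}, an antiderivative of $\phi_k$ that is orthogonal to $\phi_0$ is $O(1/N)$ at the origin. Consequently
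\[
|\chi(y)|+N^{-1/2}|b(y)|\le C\fn(y)^{-1/2}\quad(|y|\le2),\qquad\|b\|_\infty\le C\sqrt N .
\]
Letting $x\downarrow y$ in $\partial_xJ$ gives $\rho_1(y)=K_n(y,y)-\frac12b(y)\phi_{n-1}(y)$, and the bound on $\rho_1$ follows.

For \eqref{J} we may assume by symmetry that $|y|<x\le2$. Since $|J|\le1$, we may also assume that $2-|y|\ge N^{-2/3}$. We have
\[
J(x,y)=\chi(y)+\int_x^\infty\big(2K_n(t,y)-b(y)\phi_{n-1}(t)\big)\dd t .
\]
Insert the second form of \eqref{CD}. The terms without the factor $(t-y)^{-1}$ are $O(\fn(y)^{-1/2})$. For the others, split the integral at $t_0=\max(x,1+|y|/2)$, and use the second mean value theorem with \eqref{herm} and \eqref{osc}. On $[x,t_0]$ we have $\kappa(t)\sim\kappa(y)$, and the contribution is at most $C/(N\sqrt{\kappa(y)}(x-y))$. On $[t_0,\infty)$ we have $t-y\ge c\kappa(y)$, and the contribution is at most
\[
\frac C{\kappa(y)}\big(\kappa(y)^{1/4}N^{-1/2}+\kappa(y)^{-1/4}N^{-5/6}\big)\le C\fn(y)^{-1/2}.
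\]
If $y\ge-1$, then $|i-j|\le CN\sqrt{\kappa(y)}(x-y)+C$. If $y<-1$, the first contribution is also $O(\fn(y)^{-1/2})$. This proves \eqref{J}.
\end{proof}

\subsection{The GOE}
Let $\bar f_j$ be the mean of $f$ on $I_j$. Let $f_1$ interpolate the values $\bar f_j$ linearly between the midpoints of the $I_j$, and be constant beyond the extreme midpoints. Put $f_2=f-f_1$. Neighbouring intervals have comparable lengths. So Jensen's inequality, the bound on $\rho_1$, and \eqref{besov} give
\begin{equation}\label{f12}
\sum_j\Big(\int_{I_j}|f_1'|\Big)^2\le C[f]^2,\qquad\int|f_2|^q\rho_1\le C^q\iint\frac{|f(x)-f(y)|^q}{(x-y)^2}\dd x\dd y\le(Cq[f])^q .
\end{equation}
Here $\rho_1$ may be the density of either GOE$_n$ or GUE$_N$.

For a positive semidefinite matrix $L$ and $0\le\alpha\le1$, the polynomial $\sum_{|A|=n}\det(L_A)^\alpha\prod_{i\in A}h_i$ is log-concave on the positive orthant \cite[Section 1.3]{ALOV}. Apply this with $L=(K_n(x_i,x_j))$ on a fine grid and $\alpha=\beta/2$. Bounding the logarithm by its tangent at $h\equiv1$ and refining the grid, we obtain
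\[
\E\prod_ih(\lambda_i)\le\exp\int(h-1)\rho_1
\]
for bounded continuous $h>0$. With $h=\ee^{\pm f_2}$ and \eqref{f12}, this gives $\|\Tr f_2\|_*\le C[f]$ in all these ensembles. In particular $\|\Tr f_1\|_*\le C[f]$ for GUE$_N$.

Now superpose independent copies of GOE$_N$ and GOE$_{N+1}$, and order the points as $y_1<\dots<y_{2N+1}$. By \cite[Theorem 4.3]{FR},
\begin{equation}\label{FR}
(y_2,y_4,\dots,y_{2N})\ \text{is distributed as GUE}_N .
\end{equation}
Let $s,s'$ be the spins of the two copies and $D=\int f_1'ss'$. Summation by parts gives
\[
\sum_kf_1(y_k)=2\sum_kf_1(y_{2k})\pm\tfrac12D+\text{const}.
\]
By Lemma \ref{lem:spin}, $\E D^l$ for even $l$ is the integral of $\prod_if_1'(x_i)$ against a product of two Pfaffians. This product is at most the mean of the two determinants $\det[J(x_i,x_j)]$ for $n=N,N+1$. The operator $A_n=|f_1'|^{1/2}J|f_1'|^{1/2}$ is real and antisymmetric, so the Fredholm series gives
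\[
\E\cosh D\le\max_n{\det}_2(1+A_n)\le\max_n\exp\big(\tfrac12\|A_n\|_{\mathrm{HS}}^2\big)\le\exp(C[f]^2).
\]
In the last step we used \eqref{f12} and the fact that the right side of \eqref{J} is a bounded matrix on $\ell^2$, by Hilbert's inequality. Hence $\|\sum_kf_1(y_k)\|_*\le C[f]$. By independence and Jensen's inequality, the same bound holds for the part coming from GOE$_N$. Adding $f_2$ completes the proof.\qed

\section{Proof of Propositions \ref{prop:cheb} and \ref{prop:comp}}

\begin{proof}[Proof of Proposition \ref{prop:cheb}]
We may assume that $M$ is at most a small power of $N$. Let $\eta=N^{-c}$ with $c$ small, and write $\approx$ for equality up to $O_\prec(M^C(\eta+\eta^{-C}N^{-1/4}))$. Let $\Gamma$ be the part of the circle $|r|=1-1/(2M)$ on which $z=r+r^{-1}$ has $|\Im z|\ge\eta$. Put
\[
\langle A\rangle_j=\frac1{2\pi\ii}\int_\Gamma A(r)r^{-j-1}\dd r,\qquad\wt Y_j=-\tfrac12\big\langle(z+2m)(\Tr G-Nm)\big\rangle_j .
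\]
The omitted arcs have length $O(M\eta)$, and on them $z$ is at distance at least $cM^{-2}$ from $[-2,2]$. So $\wt Y_j\approx Y_j$ for $j\le M$, by \eqref{gen} and \eqref{rig}.

Let $h_e=N^{-1/2}x_e$, $D_e=\partial/\partial h_e$ and $\ell_e(z)=\Tr B_eG(z)$. Then $D_e\wt Y_j=-\frac12\langle r\partial_r\ell_e\rangle_j$, and derivatives in $r$ are controlled by Cauchy's formula. Let $\Psi=\Psi(\wt Y_1,\dots,\wt Y_M)$ have bounded derivatives of orders $0,\dots,4$. Since $N+z\Tr G=\sum_eh_e\ell_e$ and $\|G\|\le1/\eta$, the cumulant expansion gives
\begin{equation}\label{stein0}
\E[(N+z\Tr G)\Psi]\approx\sum_e\sum_{k=1}^3\frac{c_{k+1}(h_e)}{k!}\E D_e^k(\ell_e\Psi).
\end{equation}
For $k=1$, \eqref{ll} and \eqref{two} give
\begin{align*}
\sum_e\Var(h_e)D_e\ell_e&=-\sum_{a,b}s_{ab}G_{aa}G_{bb}-\big(\tfrac2\beta-1\big)\sum_{a\ne b}s_{ab}G_{ab}G_{ba}\\
&\approx-Nm^2-2m(\Tr G-Nm)-\big(\tfrac2\beta-1\big)\sum_{j\ge2}r^{2j}\Tr S^j,\\
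\sum_e\Var(h_e)\ell_e(z)\ell_e(z')&=\sum_as_{aa}G_{aa}(z)G_{aa}(z')+\frac2\beta\sum_{a\ne b}s_{ab}G_{ab}(z)G_{ba}(z')\\
&\approx rr'\Tr S+\frac2\beta\sum_{j\ge2}(rr')^j\Tr S^j .
\end{align*}
For $k=2,3$, the diagonal coordinates contribute $O(\eta^{-C}M^CN^{-1/2})$. Let $e=(a,b)$ be off-diagonal. Up to powers of $\eta^{-1}$, \eqref{ll} gives
\[
\ell_e\prec N^{-1/2},\quad D_e\ell_e=-2m^2+O_\prec(N^{-1/2}),\quad D_e^2\ell_e=6m^2\ell_e+O_\prec(N^{-1}),\quad D_e^3\ell_e=-12m^4+O_\prec(N^{-1/2}).
\]
Thus, up to $O_\prec(\eta^{-C}M^CN^{-1})$, the quantity $D_e^2(\ell_e\Psi)$ is linear in the values of $\ell_e$, with coefficients that do not depend on $e$. For bounded deterministic $c_{ab}$, the isotropic law gives $\sum_{b\ne a}c_{ab}G_{ab}\prec\eta^{-C}$. So the term $k=2$ is $\approx0$. Since $D_e^2\wt Y_j\approx2\delta_{j2}$, the term $k=3$ is $\approx-2k_4(r^4\E\Psi+r^2\E\partial_2\Psi)$.

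We collect the terms in \eqref{stein0}, using $1+zm+m^2=0$ and $v_2=k_4+\beta^{-1}\Tr S^2+O(1/N)$:
\[
(z+2m)\E[(\Tr G-Nm)\Psi]\approx-2\sum_{j\ge1}r^j\mathsf b_j\E\Psi-2\sum_{j\le M}r^jv_j\E\partial_j\Psi .
\]
Applying $-\frac12\langle\cdot\rangle_j$ gives the Stein identity $\E[(\wt Y_j-\mathsf b_j)\Psi]\approx v_j\E\partial_j\Psi$. Finally, differentiate
\[
\E\Phi\big(\mathsf b+\sqrt t(\wt Y-\mathsf b)+\sqrt{1-t}(\mathsf Y-\mathsf b)\big)
\]
in $t$, with $\mathsf Y$ independent of $H$. By the Stein identity and Gaussian integration by parts, the derivative is $O(t^{-1/2}M^CN^{-c})$. Integrating over $[0,1]$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
(a) Since $\sigma_e\sim1$, we can split off a multiple of $U$ from the Gaussian part of $H^t$. With $t_1=ct$ this gives, in law,
\[
(1+\zeta/N)H^t=\ee^{-t_1/2}W+(1-\ee^{-t_1})^{1/2}U .
\]
Here $W$ is independent of $U$ and, given $\zeta$, is $1+O(1/N)$ times a generalized Wigner matrix. By rigidity, the spectra of $W$ and $U$ lie w.o.p.\ in the set $\mathcal R=\{N\sum_i(\lambda_i-\gamma_i)^2\le N^{\eps/2}\}$. We condition $W$ on $\mathcal R$. Let $p_y\nu$ be the law of the spectrum of $\ee^{-y/2}W+(1-\ee^{-y})^{1/2}U$, and let $p=p_{t_1}$.

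Let $P_y$ be the corresponding Ornstein--Uhlenbeck semigroup. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
(P_yF(W))^2\le P_y(F^2)(W')\exp\big(CN\|W-W'\|_{\mathrm{HS}}^2/y\big).
\]
If $F$ depends only on the spectrum, so does $P_yF$, and we may take $W$ and $W'$ diagonal. Integrating $W'$ over $\mathcal R$ against $\nu$, and using duality, we get $\int p_y^2\dd\nu\le2\exp(CN^{\eps/2}/y)$. Hence $\int p_y\log p_y\,\dd\nu\le CN^{\eps/2}/y$.

We may take $W$ to be conjugation invariant. The entropy then decreases in $y$ at the rate $(\beta N_\beta)^{-1}\int|\nabla\log p_y|^2p_y\dd\nu$, and this rate is nonincreasing \cite[Chapter 5]{BGL}. Integrating over $[t_1/2,t_1]$ proves (a).

(b) Let $K=\lceil N^{c_2}\rceil$ with $c_2$ small. Divide $\{1,\dots,N\}$ into $K$ consecutive blocks $\mathcal B_k$ of size $\sim N/K$. Define the noisy block sums
\[
Z_k=\sum_{i\in\mathcal B_k}\lambda_i+K^{-1}g_k ,
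\]
where the $g_k$ are independent standard Gaussians. We compare first the conditional laws given $Z$, and then the laws of $Z$.

{\it Conditional laws.} The convex set $\Omega=\{\lambda_1<\dots<\lambda_N,\ |\lambda_i-\gamma_i|\le N^{-1/2}\}$ has overwhelming probability under both $p\nu$ and $\nu$, and we condition both measures on it. On $\Omega$, two points of the same block are at distance at most $CK^{-2/3}$. The Hessian of minus the logarithm of the density of $\nu(\cdot|Z)$, evaluated on a vector $y$, is therefore at least
\[
cK^{4/3}\sum_k\sum_{\substack{i<j\\ i,j\in\mathcal B_k}}(y_i-y_j)^2+K^2\sum_k\Big(\sum_{i\in\mathcal B_k}y_i\Big)^2\ge cNK^{1/3}|y|^2 .
\]
The conditional law of $p\nu$ given $Z$ is proportional to $p\,\nu(\cdot|Z)$. By the Bakry--\'Emery logarithmic Sobolev inequality \cite{BGL} and part (a), its relative entropy with respect to $\nu(\cdot|Z)$ is on average at most $CN^\eps t^{-2}K^{-1/3}$. If $c_*$ is small compared with $c_2$, Pinsker's inequality gives
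\begin{equation}\label{cond}
\mu(A)\le\E_\mu\,\nu(A|Z)+N^{-c}.
\end{equation}

{\it The laws of $Z$.} For $\varphi(x)=\min(x-\gamma_l,0)$, rigidity gives $\sum_{i\le l}(\lambda_i-\gamma_l)=\Tr\varphi+O_\prec(N^{-2/3})$. Since $|a_j(\varphi)|\le Cj^{-2}$, the Chebyshev partial sum $\varphi_M$ of degree $M$ satisfies $\int_{-2}^2|(\varphi-\varphi_M)'|\le CM^{-1/2}$. Take $M=K^4$ and apply \eqref{rig} to $\varphi-\varphi_M$. Each block sum then equals a deterministic affine function of $(Y_1,\dots,Y_M)$, with bounded linear coefficients, up to $O_\prec(K^{-2})$. The affine function is the same under $\mu$ and $\nu$. Because of the noise, this error changes the law of $Z$ by $O_\prec(K^{-1/2})$ in total variation.

By \eqref{rig} and the identity $\int x\,\partial_xT_j(x/2)\rho_{sc}\dd x=\delta_{j2}$, the dilation by $1+\zeta/N$ changes $Y_j$ by $\zeta\delta_{j2}+O_\prec(M^C/N)$. Averaging a bounded function of $Z$ over the noise produces a function of $Y$ whose derivatives of order at most five are $O(K^C)$. So Proposition \ref{prop:cheb} applies. Up to $N^{-c}$ in total variation, the laws of $Z$ under $\mu$ and $\nu$ are the images under one Markov kernel of two product measures $\pi$ and $\pi'$ on $\R^M$. Here $\pi$ is the law of $(\mathsf Y_j+\zeta\delta_{j2})_j$ for $H^t$, and $\pi'$ is the law of $(\mathsf Y_j)_j$ for $U$.

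For $j\ne2$, the $j$-th factors of $\pi$ and $\pi'$ are Gaussians with variances $\sim j$. By \eqref{Sj}, their means and variances differ by $O(\ee^{-cj})$. The second factor of $\pi'$ is Gaussian with variance $\sim1$, and the second factor of $\pi$ has density at most $C\ee^{-cy^2}$. The latter is clear if $\zeta$ is uniform. Under (D) it holds because $\Var(x_e^2)\ge c$, so that $v_2\sim1$ for $H^t$ when $t$ is small.

It follows that $\dd\pi/\dd\pi'$ is bounded in $L^{1+c}(\pi')$, uniformly in $M$. We apply H\"older's inequality to the function $\nu(A|Z)\in[0,1]$ and obtain $\E_\mu\nu(A|Z)\le C(\nu(A)+N^{-c})^c+N^{-c}$. Together with \eqref{cond}, this proves (b).
\end{proof}

\section{Proof of Proposition \ref{prop:high}}\label{sec:high}

Throughout, $\omega_\delta=N^{-1/2}/\delta$ and $\omega=\omega_1$. Note that $\omega_\delta\le N^{-1/10}$ for $\delta\ge N^{-2/5}$.

\subsection{Eigenvalues in small intervals}
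For smooth entries, bounds of the following kind go back to \cite{ESYw}.

\begin{lemma}\label{lem:weg}
If $|I|=\delta/N$ and $N^{-2/5}\le\delta\le C$, then $\E n_I\prec\delta$ and $\E n_I(n_I-1)\prec\delta^3$.
\end{lemma}

\begin{proof}
Let $E$ be the center of $I$, and use the variable $y=N(x-E)$. Put
\[
F_\delta=\sum_iu(y_i/\delta),\quad d=1,\qquad\text{or}\qquad F_\delta=\sum_{i\ne j}u(y_i/\delta)u(y_j/\delta),\quad d=3 .
\]
Then $F_\delta\in\cS(\omega_\delta)$ by Lemma \ref{lem:der}. Let $p(\delta)=\E F_\delta$, and note that $p(\delta)\prec1$. Fix a small $\eps'>0$ and let $\delta\le N^{-\eps'}$.

Choose an odd function $\psi(y)$ with $|\psi|\le3\delta$ as follows. It equals $y$ on $[0,2\delta]$, increases on $[2\delta,3\delta]$ at the scale $\delta$, is constant on $[3\delta,1]$, and is cut off smoothly on $[1,2]$. A dyadic decomposition of $\psi$ and Lemma \ref{lem:der} give $N\psi_e/\delta\in\cS(\omega_\delta)$. The vector field $N^{-1/2}\sum_e\psi_e\partial_e$ moves $y_i$ with velocity $\psi(y_i)$. It therefore maps $F_\delta$ to $-\delta\partial_\delta F_\delta$. Its divergence is
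\[
\mathrm{div}=\sum_i\psi'(y_i)+\beta\sum_{i<j}\frac{\psi(y_i)-\psi(y_j)}{y_i-y_j}.
\]
Each quotient is at least $-C\delta/(1+|y_i-y_j|)$, and vanishes unless $y_i$ or $y_j$ lies in $[-2,2]$. Hence $\mathrm{div}\ge d-O_\prec(\delta)$ wherever $F_\delta\ne0$.

Apply \eqref{cum}, to high order, to $N^{-1/2}\sum_e\sigma_e^{-2}\E[x_e\psi_eF_\delta]$. The terms with $j=1$ sum to $\E[F_\delta\,\mathrm{div}]-\delta p'(\delta)$. On the left side, $N^{-1/2}\Tr\wt X\psi(H)\prec\delta$. The integrands with $j\ge2$ sum to $O_\prec(N^{1/2}\delta\omega_\delta^2)=O_\prec(\omega_\delta)$. All these integrands vanish unless $F_{2\delta}\ge1$. Consequently
\[
d\,p(\delta)-\delta p'(\delta)\le N^{-\eps'/2}p(2\delta)+N^{-D}.
\]
For $q(\delta)=\delta^{-d}p(\delta)$ this reads $-\delta q'(\delta)\le8N^{-\eps'/2}q(2\delta)+N^{2-D}$. We integrate downwards from $N^{-\eps'}$, absorb the term containing $\sup q$, and get $\sup q\prec N^{3\eps'}$. Since $\eps'$ is arbitrary, the lemma follows.
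\end{proof}

Let $\gap_i=N\min_{j\ne i}|\lambda_j-\lambda_i|$, and let $\delta$ run over the dyadic numbers in $[N^{-2/5},1]$. The function
\[
W_i^\delta=u\Big(2\sum_{j\ne i}u\big(N(\lambda_j-\lambda_i)/\delta\big)\Big)
\]
is nonincreasing in $\delta$. It vanishes if $\gap_i\le\delta$, and equals one if $\gap_i\ge2\delta$. Put $w_i^1=W_i^1$, $w_i^\delta=W_i^\delta-W_i^{2\delta}$ for $\delta<1$, and $w_i^*=1-\sum_\delta w_i^\delta$. These weights are nonnegative. Define the measures $\mathsf m_\delta(I)=\E\sum_iw_i^\delta\mathbf 1(\lambda_i\in I)$, and define $\mathsf m_*$ in the same way. By Lemma \ref{lem:weg},
\begin{equation}\label{mdelta}
\mathsf m_\delta(I)\prec\delta^3\quad(|I|=\delta/N),\qquad\mathsf m_*(I)\prec N^{-6/5}\quad(|I|=N^{-7/5}).
\end{equation}
Near a matrix with $\gap_i\ge\delta/4$, we can write $\lambda_i=\text{const}+\frac\delta N\Tr\varphi(H)$ for a bump $\varphi$ at scale $\delta/N$. Lemma \ref{lem:der} therefore gives
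\begin{equation}\label{dlam}
|\partial^\alpha\lambda_i|\le C_\alpha N^{C_\alpha\eps}N^{-3/2}\omega_\delta^{|\alpha|-1}\quad\text{on }\cG_\eps\cap\{\gap_i\ge\delta/4\},\quad|\alpha|\ge1 .
\end{equation}
The inner sum in $W_i^\delta$ equals $\Tr u(N(H-\lambda_i)/\delta)-1$. So $w_i^\delta\in\cS(\omega_\delta)$ by the chain rule.

\subsection{Frequencies below $N^{3/2}$}

\begin{lemma}\label{lem:ibp}
Let $\psi$ be supported in an interval of length $C/N$, with $\|\psi^{(j)}\|_\infty\le C_jN^j$, and let $\cD=N^{-1}\sum_e\psi_e\partial_e$. If $\omega\le\theta\le2N^{-\tau}$ and $F\in\cS(\theta)$, then $|\E\cD^kF|\prec(\omega+\theta^2)^k$ for each $k$.
\end{lemma}

\begin{proof}
Write $\cD=N^{-2}\sum_e\mathsf c_e\partial_e$. By Lemma \ref{lem:der}, $\mathsf c_e=N\psi_e\in\cS(\omega)$. By its trace norm bound,
\[
R=N^{-2}\sum_e\sigma_e^{-2}x_e\mathsf c_e=N^{-1}\Tr\wt X\psi(H)\in\omega\,\cS(\omega).
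\]
We prove by induction on $k$ that
\[
|\E[A\,\partial^\alpha\cD^kF]|\prec\theta^{|\alpha|}(\omega+\theta^2)^k\qquad\text{for all $\alpha$ and all }A\in\cS(\omega).
\]
The case $k=0$ is clear. In $\partial^\alpha\cD(\cD^{k-1}F)$, consider a term in which $j\ge1$ derivatives fall on $\mathsf c_e$. By the induction hypothesis it contributes $O_\prec(\omega^j\theta^{|\alpha|-j+1}(\omega+\theta^2)^{k-1})$, which is acceptable. The remaining term is $\E[A\cD F']$ with $F'=\partial^\alpha\cD^{k-1}F$. By \eqref{cum}, up to an arbitrarily small power of $N$ it equals
\[
\E[ARF']-N^{-2}\sum_e\E[\partial_e(A\mathsf c_e)F']-N^{-2}\sum_e\sum_{j=2}^l\frac{c_{j+1}(x_e)}{j!\,\sigma_e^2}\E\,\partial_e^j(A\mathsf c_eF').
\]
The induction hypothesis applies to each term. The first two gain a factor $\omega$, and the last gains $\theta^2$.
\end{proof}

\begin{lemma}\label{lem:mid}
Let $f$ have frequency $\Lambda\in[N^{1+\tau},2N^{3/2-\tau}]$.
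\begin{enumerate}
\item[(a)] If $\Lambda\|f\|_2^2\le1$, then $\E(\Tr f(H))^2\prec N^{-\tau}$.
\item[(b)] If $\|f\|_\infty\le C$ and $\Lambda\ge N^{1+\tau}/\delta$, then $\int f\,\dd\mathsf m_\delta$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\|f\|_\infty\le C$. Fix a large $k$ and write $f=\Lambda^{-k}\varphi^{(k)}$, where $\varphi$ has frequency $\Lambda$. Then $\|\varphi^{(j)}\|_p\le C_j\Lambda^j\|f\|_p$ for $p=2,\infty$. Let $(\chi_I)$ be a smooth partition of unity subordinate to intervals $I$ of length $2/N$. Then $f=\sum_If_I$, where $f_I=\Lambda^{-k}(\chi_I\varphi)^{(k)}$. Since $\|H\|\le3$ w.o.p., only $O(N)$ intervals matter.

Given $I$, choose $\psi$ equal to one within $10/N$ of $I$, and zero at distance more than $11/N$. On functions of the eigenvalues, $\cD$ acts as $N^{-3/2}\sum_i\psi(\lambda_i)\partial/\partial\lambda_i$. Put $\theta=\Lambda N^{-3/2}$. If $\operatorname{dist}(I,I')\ge20/N$, then
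\[
\Tr f_I\,\Tr f_{I'}=\theta^{-k}\cD^k\big(\Tr(\chi_I\varphi)\,\Tr f_{I'}\big),\qquad\sum_if_I(\lambda_i)w_i^\delta=\theta^{-k}\cD^k\sum_i(\chi_I\varphi)(\lambda_i)w_i^\delta .
\]
The second identity holds because $w_i^\delta$ depends only on the differences $\lambda_j-\lambda_i$ of size at most $2/N$. The functions to which $\cD^k$ is applied lie in $N^2\cS(\theta)$. This follows from Lemma \ref{lem:der}, and in case (b) from \eqref{dlam} and $\omega_\delta\le\theta$. By Lemma \ref{lem:ibp}, both expectations are $O_\prec(N^2(\omega/\theta+\theta)^k)=O_\prec(N^{2-k\tau})$. This proves (b).

In (a), only the pairs of nearby intervals remain. By the Cauchy--Schwarz inequality and $n_I\prec1$, they contribute $O_\prec(\E\Tr\sum_If_I^2(H))+N^{-D}$. Now $\sum_If_I^2\le C\sum_{j\le k}\Lambda^{-2j}|\varphi^{(j)}|^2$. We conclude by \eqref{sample} with $\ell=N^{-1-\tau}$ and Lemma \ref{lem:weg}.
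\end{proof}

\subsection{Frequencies above $N^{3/2}$}
We first exclude arithmetic structure in pairs of eigenvectors. Let $\mathbb K=\R$ for $\beta=1$ and $\mathbb K=\C$ for $\beta=2$. For $a\ne b$, put $x_{ab}=\sqrt N\Re H_{ab}$ and
\[
d_{ab}(y)=\big(1-|\E\ee^{\ii yx_{ab}}|^2\big)^{1/2}.
\]

\begin{lemma}\label{lem:lattice}
The following holds w.o.p. Let $i\ne j$ and $V_a=\sqrt N(\mathbf u_i(a),\mathbf u_j(a))\in\mathbb K^2$. For every $b$ and every $z\in\mathbb K^2$ with $\frac12N^{-\tau}\le|z|\le N^{1/2-11\tau}$, fewer than $N/2$ indices $a\ne b$ satisfy $d_{ab}(2\Re\langle V_a,z\rangle)\le N^{-2\tau}$.
\end{lemma}

\begin{proof}
We have $d_{ab}(y)=2^{-1/2}\|1-\ee^{\ii y(x-x')}\|_{L^2}$ for independent copies $x,x'$ of $x_{ab}$. So $d_{ab}$ is even, subadditive and Lipschitz. The moment bounds give $d_{ab}(y)\ge c|y|$ for $|y|\le c$. Hence the set $\{d_{ab}\le3N^{-2\tau}\}$ meets each interval of length $c$ in a set of diameter $O(N^{-2\tau})$. With $R=N^\eps$, it follows that
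\begin{equation}\label{vol}
\operatorname{vol}\big\{y\in\mathbb K^2:|y|\le3R,\ d_{ab}(2\Re\langle y,z\rangle)\le3N^{-2\tau}\big\}\le CR^{2\beta}N^{-\tau}.
\end{equation}

Suppose that the claim fails, while $\|H\|\le3$ and $\max_a|V_a|\le R$. Let $\varrho=N^{-1/2+\tau}$. Round each $V_a$ to $\wt V_a\in\varrho\mathbb Z^{2\beta}$, and round $z$ and $\operatorname{diag}(\lambda_i,\lambda_j)$ to $\tilde z$ and $\wt\Lambda$ on a grid of mesh $1/N$. The $N\times2$ matrix $\wt V$ with rows $\wt V_a$ satisfies
\begin{equation}\label{approx}
\|H\wt V-\wt V\wt\Lambda\|_{\mathrm{HS}}^2\le CN\varrho^2,\qquad\wt V^*\wt V\ge\tfrac34N .
\end{equation}
Since $\varrho|z|\le N^{-10\tau}$, for at least $N/2$ indices $a$ the grid cell of $\wt V_a$ lies in the set \eqref{vol} associated with $\tilde z$. The number of possible data $(b,\tilde z,\wt\Lambda,\wt V)$ is therefore at most $N^{C\eps N}N^{-\tau N/2}\varrho^{-2\beta N}$.

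Fix such data. Because $|\wt V_a|\le2R$, a random choice shows that some set $A$ of $\lceil N^{1-\eps}\rceil$ indices has $\sum_{l\in A}\wt V_l^*\wt V_l\ge|A|/2$. Condition on all entries except the $H_{al}$ with $a\notin A$ and $l\in A$. The rows $a\notin A$ of $H\wt V-\wt V\wt\Lambda$ are then independent. Each has the form $\Sigma_a-y_a$, where $\Sigma_a=\sum_{l\in A}H_{al}\wt V_l$ and $y_a$ is fixed. The characteristic function of $\Sigma_a$ at $\xi\in\R^{2\beta}$ has modulus at most $\exp(-cN^{-\eps}|\xi|^2)$ for $|\xi|\le c\sqrt N/R$. Since $\varrho\sqrt N/R=N^{\tau-\eps}$, Fourier inversion gives
\[
\E\exp\big(-|\Sigma_a-y_a|^2/\varrho^2\big)\le C\varrho^{2\beta}N^{\beta\eps}.
\]
By Markov's inequality, \eqref{approx} has probability at most
\[
\ee^{CN}(C\varrho^{2\beta}N^{\beta\eps})^{N-|A|}\le N^{C\eps N}\varrho^{2\beta N}.
\]
For $\eps$ small compared with $\tau$, the union bound is negligible.
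\end{proof}

Put $\Xi_\delta=N^4$ if (D) holds, and $\Xi_\delta=N^{2-12\tau}\delta$ otherwise. In both cases $\Xi_\delta\ge N^{3/2}$.

\begin{lemma}\label{lem:res}
Let $i\ne j$ and $N^{3/2-\tau}\le\max(|\xi|,|\xi'|)\le\Xi_\delta$. Then $\E[w_i^\delta w_j^\delta\ee^{\ii\xi\lambda_i+\ii\xi'\lambda_j}]$ is negligible. So is $\E[w_i^\delta\ee^{\ii\xi\lambda_i}]$ for $N^{3/2-\tau}\le|\xi|\le\Xi_\delta$.
\end{lemma}

\begin{proof}
Write either quantity as $\E[A\ee^{\ii\Theta}]$, with $\xi'=0$ in the second case, and let $\theta=N^{-3/2}\max(|\xi|,|\xi'|)$. Choose uniformly a set $\mathcal M$ of $M=\lceil N^{5\tau}\rceil$ coordinates, and resample them independently. Without (D) we resample from their laws, and put $\ell=1$. Under (D) we put $\ell=\min(1,1/\theta)$, and resample $x_e$ conditionally on the cell $[k\ell,(k+1)\ell)$ that contains it. In both cases the new vector $x+\Delta$ has the law of $x$, and
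\begin{equation}\label{small}
|\Delta_e|\prec\ell,\qquad M\ell\omega_\delta\le CN^{-\tau},\qquad\theta\omega_\delta M^2\ell^2\le CN^{-2\tau}.
\end{equation}

We may assume that $x\in\cG_\eps$. By \eqref{stable} and delocalization, along the segment from $x$ to $x+\Delta$ the eigenvalues move by at most $MN^{-3/2+C\eps}$, which is much less than $\delta/N$. If one of the gaps involved in $A$ is below $\delta/2$ at $x$, then $A(x+\Delta)=0$. Otherwise \eqref{dlam} applies along the whole segment. Let $\theta_e=\partial_e\Theta(x)$. By \eqref{dlam} and \eqref{small}, the $k$-th derivative on $[0,1]$ of
\[
y\mapsto A(x+y\Delta)\exp\ii\Big(\Theta(x+y\Delta)-y\sum_e\theta_e\Delta_e\Big)
\]
is $O_\prec(N^{-k\tau})$. Taylor's theorem gives
\[
A\ee^{\ii\Theta}(x+\Delta)=P(\Delta)\,\ee^{\ii\sum_e\theta_e\Delta_e}+O_\prec(N^{-k\tau}),
\]
where $P$ is a polynomial of degree less than $k$ whose coefficients depend on $x$ and are $O_\prec(1)$.

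Given $x$ and $\mathcal M$, the $\Delta_e$ are independent. Let $\varphi_e$ be their conditional characteristic functions. Each monomial of $P$ contributes at most $N^C$ times the product of $|\varphi_e(\theta_e)|$ over all but $k$ elements of $\mathcal M$. It therefore suffices to show that w.o.p.
\begin{equation}\label{good}
\#\{e:1-|\varphi_e(\theta_e)|^2\ge N^{-4\tau}\}\ge N^{2-\tau/2}.
\end{equation}
Indeed, $\mathcal M$ then contains at least $cN^{9\tau/2}$ such coordinates w.o.p., and the product is at most $\exp(-cN^{\tau/2})$. Note that
\[
\theta_e=N^{-1/2}\Tr B_e(\xi\mathbf u_i\mathbf u_i^*+\xi'\mathbf u_j\mathbf u_j^*).
\]

Suppose first that (D) is not assumed. For the coordinate $x_{ab}$ we have $\theta_e=2\Re\langle V_a,z_b\rangle$, where $z_b=N^{-1}(\xi\mathbf u_i(b),\xi'\mathbf u_j(b))$. Here $\sum_b|z_b|^2\ge N\theta^2$ and $|z_b|\prec\theta$. So at least $N^{1-\eps}$ indices $b$ have $\theta/2\le|z_b|\le N^\eps\theta$. Since $N^{-\tau}\le\theta\le N^{1/2-12\tau}$, Lemma \ref{lem:lattice} gives \eqref{good}.

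Now assume (D). We have $\sum_e\theta_e^2\ge N^2\theta^2$ and $|\theta_e|\prec\theta$. So at least $N^{2-\eps}$ coordinates have $|\theta_e|\ge\theta/2$. Call a cell light if its probability is below $N^{-\tau/2}\ell$. A coordinate lies in a light cell with probability at most $N^{-\tau/3}$, so w.o.p.\ at most $2N^{2-\tau/3}$ coordinates do. For the others, $\Delta_e/\ell$ has density at most $CN^{\tau/2}$ on an interval of length one.

Let $y,y'$ be independent, with a common density bounded by $B$ on a unit interval. Then $\xi(y-y')$ is at distance at least $cB^{-1}\min(1,|\xi|)$ from $2\pi\mathbb Z$ with probability at least $1/2$. Hence, for coordinates with $|\theta_e|\ge\theta/2$ in a cell that is not light,
\[
1-|\varphi_e(\theta_e)|^2\ge cN^{-\tau}\min(1,\ell^2\theta_e^2)\ge cN^{-3\tau}.
\]
This proves \eqref{good}.
\end{proof}

\subsection{Completion of the proof}
By Lemma \ref{lem:mid}(a) we may assume that $\Lambda>2N^{3/2-\tau}$. Write $\Tr f(H)=X_*+\sum_\delta X_\delta$, where $X_\delta=\sum_if(\lambda_i)w_i^\delta$ and $X_*=\sum_if(\lambda_i)w_i^*$. There are $O(\log N)$ terms. By the Cauchy--Schwarz inequality, \eqref{sample} and \eqref{mdelta},
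\[
\E X_*^2\le N\int f^2\dd\mathsf m_*\prec N^{-1/5}.
\]

Suppose that $2\Lambda\le\Xi_\delta$. Since $\|\hat f\|_1\le C$, Fourier inversion and Lemma \ref{lem:res} show that the terms $i\ne j$ in $\E X_\delta^2$ are negligible. The terms $i=j$ sum to at most $\E\Tr f^2(H)\prec N^{-2/5}$, by \eqref{sample} and Lemma \ref{lem:weg}. Under (D) with $\Lambda\le N^3$ this covers every $\delta$, and the second claim of the proposition follows.

It remains to treat $2\Lambda>\Xi_\delta=N^{2-12\tau}\delta$. We claim that
\begin{equation}\label{fine}
\mathsf m_\delta(I)\prec N^{1+\tau}\delta^2|I|\qquad\text{for }|I|=2/\Xi_\delta .
\end{equation}
Let $E$ be the center of $I$. Majorize $\mathbf 1_I$ by $h(x)=h_0(\Xi_\delta(x-E))$, where $h_0\ge0$ is a fixed Schwartz function with $\hat h_0$ supported in $[-1,1]$. Put $\Lambda_0=N^{1+\tau}/\delta\le\Xi_\delta$. The dyadic pieces of $h-h_{\le\Lambda_0}$ have negligible integrals against $\mathsf m_\delta$. This follows from Lemma \ref{lem:mid}(b) for frequencies up to $2N^{3/2-\tau}$, and from Lemma \ref{lem:res} for the higher ones. Moreover,
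\[
|h_{\le\Lambda_0}(x)|\le C|I|\Lambda_0(1+\Lambda_0|x-E|)^{-2}.
\]
By \eqref{mdelta}, the integral of $h_{\le\Lambda_0}$ is $O_\prec(|I|\Lambda_0\delta^3)$, which proves \eqref{fine}.

Finally, \eqref{sample} and \eqref{fine} give
\[
\E X_\delta^2\le N\int f^2\dd\mathsf m_\delta\prec N^{2+\tau}\delta^2/\Xi_\delta\le N^{13\tau}.
\]
This completes the proof of Proposition \ref{prop:high}.\qed

\end{document}
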